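\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\numberwithin{equation}{section}

\newcommand{\SG}{\mathrm{SG}}
\newcommand{\DF}{\mathcal{E}}
\newcommand{\Mag}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Magnetic delocalization on SG]{Delocalization by magnetic fields on the Sierpinski Gasket}
\author{Claude}
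\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Laplacian on a Sierpinski lattice without boundary has a complete set of finitely supported eigenfunctions. We prove that a uniform magnetic field typically leaves no eigenfunctions at all: if the flux $\alpha$ through a unit triangle is such that $e^{i\alpha}$ is transcendental, then the spectrum is purely continuous on every such lattice. We also prove that the self-similar field with a quarter of a flux quantum through every upright triangle produces absolutely continuous spectrum on the one-sided lattice, and that a related locally exact form does so on the infinite fractal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An electron on the Sierpinski Gasket (SG) can be trapped by interference alone. The Laplacian has compactly supported eigenfunctions of very high multiplicity \cite{DABK,FS,BK}, and Teplyaev \cite{Tep} proved that on every Sierpinski lattice without boundary they are complete. Physicists have asked since the early 1980s what a magnetic field does to this picture \cite{RT,Alex,BKP,Ghez,Bel}. Wang \cite{Wang} argued that the field splits the degenerate levels into extended states, and Chakrabarti \cite{Chak} saw numerical signs of a continuum on a closely related graph. The rigorous results so far describe situations in which localization survives. Hyde, Kelleher, Moeller, Rogers and Seda \cite{HKMRS} showed that a field through finitely many holes of SG changes most eigenfunctions only by a gauge transformation. Chen and Guo \cite{CG} developed spectral decimation for a two-parameter family of fields that includes the uniform ones, and found that the infinite lattice has pure point spectrum when the fluxes are $0$ or $\pi$. To our knowledge the spectral type has not been determined for any field that breaks time reversal symmetry at every scale.

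We prove that magnetic delocalization does occur, in two forms. The first concerns the uniform field with flux $\alpha$ through a unit triangle. If $e^{i\alpha}$ is transcendental, so for all but countably many $\alpha$, then the magnetic Laplacian has no eigenvalues on any Sierpinski lattice without boundary (Theorem~\ref{thm:uniform}). The proof has two independent parts. For any field whose flux through a cell depends only on the size of the cell, every eigenspace is spanned by finitely supported functions (Theorem~\ref{thm:span}). For transcendental $e^{i\alpha}$ there are no finitely supported eigenfunctions, which we show by reducing the decimation modulo $2$ (Proposition~\ref{prop:mod2}). The second form is stronger but needs a particular field. If every upright triangle of every size carries flux $\pi/2$, then the one-sided lattice has absolutely continuous spectrum. The same is true on the infinite fractal for an explicit form that is locally exact in the sense of \cite{HKMRS} (Theorem~\ref{thm:ac}). We do not decide how the continuous spectrum of the uniform field divides into singular and absolutely continuous parts.

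The decimation in Section~\ref{sec:decimation} is a form of the recursion in \cite{Alex,CG}. That finitely supported eigenfunctions correspond to a loss of degree in the renormalization is an idea of Sabot \cite{Sab03}, who also proved that they are complete on almost every lattice when they exhaust the density of states \cite{Sab04}. The proof of Theorem~\ref{thm:span} is in the spirit of Gordon's lemma \cite{Gor}. Singular continuous spectrum without a field is known on other self-similar graphs and for special gluings of gaskets \cite{Quint,CT,ST}, and absolutely continuous spectrum is known for periodic gluings \cite{ST}. We know of no earlier proof of absolutely continuous spectrum on the infinite gasket itself. The mechanism behind Theorem~\ref{thm:ac} is a chiral edge state, of the kind studied numerically on fractals in \cite{BCN,FKN}.

\section{Magnetic operators and decimation on the Sierpinski lattice}\label{sec:decimation}

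Let $G_0$ be a triangle with corners labelled counterclockwise by $j\in\Z/3$. Form $G_{n+1}$ from three copies of $G_n$, indexed by $j\in\Z/3$, by identifying corner $1$ of copy $j$ with corner $2$ of copy $j+1$. Corner $j$ of $G_{n+1}$ is corner $0$ of copy $j$. The other vertices are called interior, and $G_n$ has $3\nu_n$ of them, where $\nu_n=(3^n-1)/2$.

A \emph{Sierpinski lattice} $\Gamma$ is the union of graphs $C_0\subset C_1\subset\dotsb$, where $C_n$ is one of the three copies of $G_n$ that make up $C_{n+1}$. It is a union of copies of $G_n$, the \emph{$n$-cells}, which are upright triangles of side $2^n$. If every vertex is interior to $C_n$ for large $n$ we say $\Gamma$ is \emph{without boundary}. Then each corner of an $n$-cell lies in exactly one other $n$-cell. Otherwise one vertex $o$ is a corner of all large $C_n$, and $\Gamma$ is the \emph{one-sided lattice} $\Gamma_+$.

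Given a real antisymmetric function $A$ on directed edges, let
\[
(H\psi)(x)=\sum_{y\sim x}e^{iA(x,y)}\psi(y),\qquad \psi\in\ell^2(\Gamma).
\]
The magnetic Laplacian is $H-4$ on a lattice without boundary, and a rank one perturbation of $H-4$ on $\Gamma_+$, so we work with $H$.

\begin{defn}
The field is \emph{hierarchical} if the sum of $A$ counterclockwise around an $n$-cell is equal, modulo $2\pi$, to a number $F_n$ that depends only on $n$. It is \emph{uniform} with flux $\alpha$ if $F_n=4^n\alpha$.
\end{defn}

The $F_n$ give the flux through every face, so they determine $H$ up to a gauge transformation. We fix a convenient gauge on $G_n$. Put
\[
r=e^{iF_0/3},\qquad \omega_n=e^{i(2F_n-F_{n+1})/3},\qquad \Omega_n=\omega_n^3,
\]
and let $H_0(j,j+1)=r$ and $H_0(j+1,j)=r^{-1}$. Identify a function $\psi$ on $G_{n+1}$ with a triple $(\psi_j)$ of functions on $G_n$ that satisfy $\psi_{j+1}(2)=\omega_n\psi_j(1)$, the value of $\psi$ at this junction being $\psi_j(1)$. Define $H_{n+1}\psi$ to be
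\[
(H_n\psi_j)(1)+\omega_n^{-1}(H_n\psi_{j+1})(2)
\]
at the junction, and $H_n\psi_j$ at the vertices that lie only in copy $j$. By induction the product of the entries of $H_n$ along each side of $G_n$ is $e^{iF_n/3}$. Hence every $n$-cell of $\Gamma$ is gauge equivalent to $(G_n,H_n)$.

The rotation $(R\psi)_j=\psi_{j+1}$ commutes with $H_n$, moves every vertex, and acts on corner values by $(Rf)(j)=f(j+1)$. With $\zeta=e^{2\pi i/3}$, we call the eigenspace $R\psi=\zeta^{-k}\psi$ \emph{sector $k$}. The \emph{Dirichlet eigenvalues} of $G_n$ are the eigenvalues of the restriction of $H_n$ to the interior vertices. If $z$ is not one of them, any corner values $f$ extend uniquely to a function $\psi$ with $H_n\psi=z\psi$ in the interior. Let $\Lambda_n(z)f$ be the restriction of $-H_n\psi$ to the corners. By symmetry
\[
\Lambda_n=c_n+a_nR+b_nR^{-1},\qquad\text{with eigenvalues}\quad \lambda_{n,k}=c_n+a_n\zeta^{-k}+b_n\zeta^k .
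\]
These are rational functions of $z$, bounded at infinity, and $c_0=0$, $a_0=-r$, $b_0=-r^{-1}$.

\begin{lem}\label{lem:dec}
With $\omega=\omega_n\zeta^k$, let
\[
D_{n,k}=z+2c_n+a_n\omega+b_n\omega^{-1},\qquad N_{n,k}=(a_n+b_n\omega)(b_n+a_n\omega^{-1}).
\]
Then $\lambda_{n+1,k}=c_n-N_{n,k}/D_{n,k}$. A zero of $D_{n,k}$ that is not a Dirichlet eigenvalue of $G_n$ is a Dirichlet eigenvalue of $G_{n+1}$.
\end{lem}
\begin{proof}
In sector $k$ we have $\psi_j=\zeta^{-kj}\psi_0$, so $\psi_0$ has corner values of the form $f=(f_0,f_1,\omega f_1)$. The eigenvalue equation at a junction reads
\[
0=zf_1+(\Lambda_nf)(1)+\omega^{-1}(\Lambda_nf)(2)=D_{n,k}f_1+(b_n+a_n\omega^{-1})f_0,
\]
while $(\Lambda_nf)(0)=c_nf_0+(a_n+b_n\omega)f_1$. Eliminate $f_1$ for the first claim, and take $f_0=0$ for the second.
\end{proof}

The construction of $H_n$ and the lemma are purely algebraic. They hold over any field that contains $r$, the $\omega_n$ and a primitive cube root of unity.

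\section{Eigenfunctions on lattices without boundary}\label{sec:span}

In this section we show that an eigenfunction which is orthogonal to the finitely supported ones must put a definite part of its mass on the neighbors of each large cell. This is not possible in $\ell^2$.

\begin{thm}\label{thm:span}
For a hierarchical field on a Sierpinski lattice without boundary, each eigenspace of $H$ is the closed span of its finitely supported elements.
\end{thm}
\begin{proof}
Fix $E\in\R$ and $n\geq1$. Let $\mathcal S$ be the space of functions on $G_n$ with $H_n\phi=E\phi$ in the interior. The Cauchy data of $\phi\in\mathcal S$ at corner $j$ are
\[
\gamma_j\phi=\bigl(\phi(j),\ \tfrac E2\phi(j)-(H_n\phi)(j)\bigr)\in\C^2 .
\]
Let $\mathcal L\subset\mathcal S$ be the common kernel of the $\gamma_j$. Its elements extend by zero to finitely supported eigenfunctions on $\Gamma$.

Since $H_n$ is Hermitian, $\sum_j[\gamma_j\phi,\gamma_j\phi']=0$ for $\phi,\phi'\in\mathcal S$, where $[x,y]=\bar x_1y_2-\bar x_2y_1$. If $\phi$ and $\phi'$ lie in the same sector the three terms are equal, so each vanishes. The form $[\cdot,\cdot]$ is nondegenerate, so $\gamma_0$ has rank at most one on each sector. Thus $\mathcal S\ominus\mathcal L$ has an orthonormal basis $\{e_k\}$ with at most one element in each sector $k$. Write $g_k=\gamma_0e_k\neq0$, so that $\gamma_je_k=\zeta^{-kj}g_k$, and let $Q=\sum_kg_kg_k^*$. Then $\gamma_j\gamma_j^*=Q$ for every $j$. Hence for all $\phi\in\mathcal S$ the vector $\gamma_j\phi$ lies in the range of $Q$, and
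\begin{equation}\label{eq:mass}
\|\phi\|^2\geq\langle\gamma_j\phi,Q^{-1}\gamma_j\phi\rangle,
\end{equation}
where $Q^{-1}$ is the inverse of $Q$ on its range.

Suppose that $H\psi=E\psi$, $\|\psi\|=1$, and $\psi$ is orthogonal to all finitely supported eigenfunctions. Identify $C_n$ with $G_n$. The restriction of $\psi$ to $C_n$ is orthogonal to $\mathcal L$, so it equals $\sum_kt_ke_k$. As $n\to\infty$ the mass of $\psi$ outside the interior of $C_{n-1}$ tends to zero, and $R$ moves this interior off itself. Therefore $\langle\psi,R^{\pm1}\psi\rangle_{C_n}\to0$, and the squared norm of the projection of $\psi|_{C_n}$ to each sector tends to $1/3$. For large $n$ it follows that
\begin{equation}\label{eq:spread}
\sum_j(\gamma_j\psi)(\gamma_j\psi)^*=3\sum_k|t_k|^2g_kg_k^*\geq\tfrac12Q .
\end{equation}

Let $\sigma=\operatorname{diag}(1,-1)$. The eigenvalue equation at corner $j$ of $C_n$ says that the restriction of $\psi$ to the other $n$-cell at that corner has Cauchy data $\sigma\gamma_j\psi$ there, up to a unimodular factor. By \eqref{eq:mass} and \eqref{eq:spread}, the squared norms of $\psi$ on these three cells sum to at least $\frac12\Tr(Q^{-1}\sigma Q\sigma)$.

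If $Q$ is invertible then $Q^{-1}\sigma Q\sigma$ has positive eigenvalues and determinant $1$, so its trace is at least $2$. If $Q$ has rank one, then its range contains both $\gamma_j\psi$ and $\sigma\gamma_j\psi$, and these are non-zero for some $j$. In that case $\sigma Q\sigma=Q$ and the trace is $1$. So the sum is at least $1/2$ for all large $n$. But the three cells are disjoint from the interior of $C_n$, so the sum tends to zero. This is a contradiction.
\end{proof}

\section{Spectra of magnetic operators with uniform field}\label{sec:uniform}

\begin{thm}\label{thm:uniform}
Suppose the field is uniform with flux $\alpha$, and $e^{i\alpha}$ is transcendental. Then $H$ has purely continuous spectrum on every Sierpinski lattice without boundary. Moreover the Dirichlet eigenvalues of each $G_n$ are simple.
\end{thm}

\begin{rmk}
By the theorems of Lindemann and Gelfond--Schneider, the hypothesis holds if $\alpha$ is a non-zero algebraic number or $\alpha/\pi$ is an algebraic irrational. Some restriction on $\alpha$ is needed, even apart from $\alpha\in\pi\Z$. For $\alpha=\pi/4$, $z=-\sqrt2$ and $\omega=-r^2$ we have $D_{0,k}=a_0+b_0\omega=0$, which gives an eigenfunction supported on three vertices.
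\end{rmk}

For the uniform field $\omega_n=r^{-2\cdot4^n}$, so the entries of $H_n$ lie in $\Z[r^{\pm1}]$ and we may reduce them modulo $2$. Treat $r$ as an indeterminate, let $\K$ be an algebraic closure of $\F_2(r)$, and take $\zeta\in\F_4$. The advantage of characteristic $2$ is that the $\omega_n$ are high powers of Frobenius, so they behave as constants under differentiation.

\begin{prop}\label{prop:mod2}
Over $\K$, each $\lambda_{n,k}$ has exactly $\nu_n$ poles counted with multiplicity, and no two of $\lambda_{n,0},\lambda_{n,1},\lambda_{n,2}$ have a common pole.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}, given the proposition]
Let $H_{n,k}$ be the Dirichlet operator in sector $k$. It is a $\nu_n\times\nu_n$ matrix over $\Z[\zeta][r^{\pm1}]$, with characteristic polynomial $\chi_{n,k}$. Let $\beta$ be the functional $\phi\mapsto(H_n\phi)(0)$ on this sector. Up to an additive constant, $-\lambda_{n,k}=\beta(z-H_{n,k})^{-1}v$ for a fixed vector $v$. So the denominator of $\lambda_{n,k}$ divides $\chi_{n,k}$. If $\beta$ annihilated an eigenvector of $H_{n,k}$, we could pass to the quotient by that vector, and the denominator would have degree less than $\nu_n$.

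The proposition therefore shows that over $\K$ the $\chi_{n,k}$ are pairwise coprime and $\beta$ annihilates no eigenvector. Equivalently, the resultants of pairs of the $\chi_{n,k}$, and the determinants with rows $\beta H_{n,k}^l$ for $0\leq l<\nu_n$, are non-zero modulo $2$. These are Laurent polynomials in $r$ with algebraic coefficients, so they do not vanish at the transcendental number $e^{i\alpha/3}$.

Thus, over $\C$, different sectors have no Dirichlet eigenvalue in common, and $\beta$ is injective on each eigenspace of the Hermitian matrix $H_{n,k}$. This gives simplicity. It also shows that the $R$-invariant space $\mathcal L$ in the proof of Theorem~\ref{thm:span} is zero for all $n$ and $E$. A finitely supported eigenfunction on $\Gamma$ would lie in $\mathcal L$ for large $n$, so there is none. By Theorem~\ref{thm:span}, $H$ has no eigenvalues.
\end{proof}

For the rest of this section we work in characteristic $2$. Put $A_j=a_j/z$ and $B_j=b_j/z$, and divide $D_{j,k}$ by $z$ and $N_{j,k}$ by $z^2$ without changing the notation. With $\omega=\omega_j\zeta^k$, Lemma~\ref{lem:dec} becomes
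\begin{equation}\label{eq:dec2}
\begin{gathered}
D_{j,k}=1+A_j\omega+B_j\omega^{-1},\qquad N_{j,k}=A_j^2\omega^{-1}+B_j^2\omega,\\
A_{j+1}=\sum_k\zeta^k\mu_{j,k},\qquad B_{j+1}=\sum_k\zeta^{-k}\mu_{j,k},\qquad\text{where } \mu_{j,k}=N_{j,k}/D_{j,k}.
\end{gathered}
\end{equation}
The elements $A_0=r/z$ and $B_0=1/(rz)$ are algebraically independent, and $\omega_j=(B_0/A_0)^{4^j}$. So everything in \eqref{eq:dec2} lies in the rational function field $L=\F_4(A_0,B_0)$. Define
\[
\Delta_j=\prod_kD_{j,k},\qquad \Pi_j=A_jB_j+A_j^3+B_j^3,\qquad \varpi_j=dA_j\wedge dB_j,
\]
where $d$ is the exterior derivative of $L$ over $\F_4$.

\begin{lem}\label{lem:jac}
For $j\geq1$ we have $\varpi_{j+1}=(\Pi_j/\Delta_j)^2\varpi_j$. Also $\varpi_1=J\Delta_0^{-2}\varpi_0$, where
\[
J=z^{-6}\bigl((\tau+1)^2z+\tau\bigr)\bigl(\tau z^2+z+\tau\bigr),\qquad \tau=r^3+r^{-3}.
\]
No zero of $J$ is integral over $\F_2[r^{\pm1}]$.
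\end{lem}
\begin{proof}
We drop the index $j$, and write $i,k$ for the two sectors other than $l$. Since $\zeta+\zeta^{-1}=1$, we have $\varpi_{j+1}=\sum_ld\mu_i\wedge d\mu_k$.

If $j\geq1$ then $\omega$ is a square, so $dN_k=0$ and $dD_i\wedge dD_k=\varpi_j$. Hence $\Delta^2\varpi_{j+1}=\sum_lN_iN_kD_l^2\,\varpi_j$. Now $N_iN_k=A^2B^2+N_l^2$, $\sum D_l=1$ and $\sum N_lD_l=A^3+B^3$, so the sum is $\Pi^2$.

If $j=0$, put $P=AB$, $T=A^3+B^3$ and $\sigma_k=A\zeta^{-k}+B\zeta^k$. The $\sigma_k$ are the roots of $X^3+PX+T$. Since $\omega_0=B/A$, we have $D_k=1+\sigma_k$ and $N_k=\sigma_k^4/P$, so $d\mu_k=\mu_k(dP/P+d\sigma_k/D_k)$. Using $d\sigma_i\wedge d\sigma_k=\varpi_0$ and $dP\wedge d\sigma_k=\sigma_k\varpi_0$ we find
\[
P^3J=\sum_l(\sigma_i\sigma_k)^4(P+\sigma_l)(1+\sigma_l^2).
\]
The first four power sums of the products $\sigma_i\sigma_k=T/\sigma_l$ are $P$, $P^2$, $P^3+T^2$ and $P^4$. Therefore $P^3J=P^5+P^3T+T^3+P^3T^2+PT^3$. Substituting $P=z^{-2}$ and $T=\tau z^{-3}$ gives
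\[
z^6J=(\tau^3+\tau)z^3+z^2+\tau^3z+\tau^2,
\]
which factors as stated.

An element integral over $\F_2[r^{\pm1}]$ is integral over $\F_2[\tau]$, so its minimal polynomial over $\F_2(\tau)$ has coefficients in $\F_2[\tau]$. The zeros of $J$ have minimal polynomials $z+\tau/(\tau+1)^2$ and $z^2+z/\tau+1$. The second is irreducible because $\tau=z/(z+1)^2$ has degree $2$ in $z$. Neither has coefficients in $\F_2[\tau]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mod2}]
We show by induction on $n$ that the proposition holds at level $n$, and that there is no $E\in\K$ at which
\begin{enumerate}[(I)]
\item $D_{n,k}=N_{n,k}=0$ for some $k$, or
\item two of $D_{n,0},D_{n,1},D_{n,2}$ vanish.
\end{enumerate}
The proposition is trivial at level $0$.

\emph{Step 1: counting poles.} Suppose the proposition holds at level $n$, so that the poles of the $\lambda_{n,l}$ are all the Dirichlet eigenvalues of $G_n$. We have
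\[
zD_{n,k}=z+\sum_l(\omega\zeta^l+\omega^{-1}\zeta^{-l})\lambda_{n,l},
\]
and no coefficient vanishes because $\omega$ is transcendental. This function has $3\nu_n$ finite poles and a simple pole at infinity. So it has $3\nu_n+1=\nu_{n+1}$ zeros, at each of which $\Lambda_n$ is finite. By Lemma~\ref{lem:dec} they are Dirichlet eigenvalues of $G_{n+1}$, and hence are integral over $\F_2[r^{\pm1}]$.

None of these zeros is $z=0$. To see this, we claim that at $z=0$ the numbers $a_n,b_n$ are finite and non-zero, and that $u_n=(a_n/b_n)^3$ is an odd power of $\Omega_0$. This holds for $n=0$, since $u_0=\Omega_0^{-1}$. If it holds for $n$, then $u_n\neq1$ and $u_n\Omega_n^2\neq1$, because $\Omega_n=\Omega_0^{4^n}$. Thus $a_n\omega+b_n\omega^{-1}\neq0$, and at $z=0$
\[
\lambda_{n+1,k}=c_n+\frac{b_n^2}{a_n}+\frac{a_n^3+b_n^3}{a_n(a_n^3\Omega_n^2+b_n^3)}\bigl(a_n^2\omega^4+a_nb_n\omega^2+b_n^2\bigr).
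\]
Reading off $a_{n+1}$ and $b_{n+1}$ gives $u_{n+1}=u_n^{-1}\Omega_n^{-2}$, which proves the claim.

If (I) and (II) do not occur at level $n$, then each zero of $D_{n,k}$ is a pole of $\lambda_{n+1,k}$ of the same order. There are no other poles, since there are at most $\nu_{n+1}$. So the proposition holds at level $n+1$. It remains to derive a contradiction from the assumption that (I) or (II) occurs at level $n$ at a point $E$, and that neither occurs at any lower level. We know that $E$ is non-zero and integral.

\emph{Step 2: orders of vanishing.} Write $\ord$ for the order of vanishing at $z=E$. For $j\leq n$, let $e_j\geq0$ be the order of the pole of $\Lambda_j$ at $E$. Then $e_0=e_n=0$, and Step~1 gives the following for $j<n$.
\begin{itemize}
\item If $e_j=0$, then $\ord\Delta_j=e_{j+1}$.
\item If $e_j>0$, then $\ord A_j=\ord B_j=-e_j$, $\ord\Delta_j=-3e_j$ and $e_{j+1}=0$.
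\end{itemize}
Also $A_j$ and $B_j$ do not both vanish at $E$. If they did, the same would hold at all later levels, and $D_{n,k}(E)$ would be $1$.

Put $s_j=A_j/B_j$, $u_j=s_j^3$ and $\epsilon_j=(A_j^3+B_j^3)/(A_jB_j)$, so that $\Pi_j=A_jB_j(1+\epsilon_j)$. Suppose $\lambda_{j,l}$ has a pole at $E$. Then $u_j(E)=1$. The function $\sigma=A_j\zeta^{-l}+B_j\zeta^l$ is the sum of the other two $\lambda_{j,k}/z$, so it is finite at $E$. Since $\epsilon_j=\sigma+\sigma^3/(A_jB_j)$, we get $\epsilon_j(E)=\sigma(E)$.

Call level $j$ \emph{critical} if $s_j(E)\neq0,\infty$ and $\epsilon_j(E)=1$. At a level that is not critical we have $\ord\Pi_j=-2e_j$, and so, if $j<n$,
\begin{equation}\label{eq:tele}
\ord(\Pi_j/\Delta_j)=e_j-e_{j+1}.
\end{equation}

\emph{Step 3: critical levels.} From \eqref{eq:dec2}, (I) holds at level $j$ exactly when the level is critical and $u_j(E)=\Omega_j$. Dropping the index $j$, we also have $B=\epsilon s/(1+s^3)$ and
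\[
\mu_k+\frac{B^2}{A}=\frac{\omega+\epsilon s}{\omega(1+s^3)/\epsilon+s^2\omega^2+s}.
\]
When $\epsilon=1$ the denominator is $(\omega+s)(1+s^2\omega)$. So at a critical level $j<n$ the right side has the value $1/(1+t\zeta^k)$ at $E$, where $t=s_j(E)^2\omega_j$. If $t^3\neq1$, this gives $A_{j+1}=t^2/(1+t^3)$ and $B_{j+1}=t/(1+t^3)$ at $E$. If $t^3=1$, then one of the three values is infinite and the other two sum to $1$. In both cases level $j+1$ is critical, and
\begin{equation}\label{eq:ucrit}
u_{j+1}(E)=u_j(E)^2\,\Omega_j .
\end{equation}

\emph{Step 4: a level at which the values are squares.} Let $\Bbbk\subset\K$ be the field of finite values at $E$ of elements of $L$. We claim that there is $l$ with $1\leq l\leq n$ such that no level below $l$ is critical, $e_l=0$, and $A_l(E)$ and $B_l(E)$ are squares in $\Bbbk$.

In case (I), let $l$ be the first critical level and put $q=n-l$. From \eqref{eq:ucrit}, $\Omega_{j+1}=\Omega_j^4$ and $u_n(E)=\Omega_n$ we obtain $u_l(E)^2=\Omega_l^{2^q+1}$. This excludes $l=0$, since $u_0=\Omega_0^{-1}$. Hence $u_l(E)=\Omega_{l-1}^{2(2^q+1)}$. This is not $1$, so $e_l=0$. It is a square in $\Bbbk$, and therefore so are the values of $s_l=u_l/s_l^2$, $B_l=s_l/(1+u_l)$ and $A_l=s_lB_l$.

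In case (II), take $l=n$. If $k$ is the remaining sector, then $D_{n,k}(E)=1$, and we find $A_n(E)=\omega^{-1}$ and $B_n(E)=\omega$ with $\omega=\omega_n\zeta^k$. Then $u_n(E)=\Omega_n^{-2}$, which excludes $n=0$, so $\omega$ is a square in $\Bbbk$. Also $\epsilon_n(E)=\Omega_n+\Omega_n^{-1}\neq1$, so by Step~3 no level is critical. This proves the claim.

\emph{Step 5: conclusion.} The polynomials in $\F_4[A_0,B_0]$ that vanish at $z=E$ form a prime ideal. It is non-zero because $\K$ has transcendence degree one, and it is not maximal because $A_0/B_0=r^2$ is transcendental. So it is generated by an irreducible polynomial $h$. The localization $\mathcal O$ at $h$ is a discrete valuation ring, so it is the set of elements of $L$ with $\ord\geq0$, and its residue field is $\Bbbk$.

By Step~4 we can write $A_l=f^2+hg$ and $B_l=f'^2+hg'$ with $f,g,f',g'\in\mathcal O$. Then $\varpi_l=d(hg)\wedge d(hg')\in h\mathcal O\,\varpi_0$. On the other hand, Lemma~\ref{lem:jac} and \eqref{eq:tele} give
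\[
\ord(\varpi_l/\varpi_0)=\ord J-2e_1+2\sum_{j=1}^{l-1}(e_j-e_{j+1})=\ord J .
\]
Thus $J(E)=0$. Since $E$ is integral, this contradicts Lemma~\ref{lem:jac}.
\end{proof}

\section{Absolutely continuous spectrum via circulators}\label{sec:ac}

We now treat the lattice $\Gamma_+$ and the corresponding fractal together. Let $\SG_\infty$ be obtained from $\Gamma_+$ by replacing each $0$-cell with a copy of SG, carrying its standard measure and Dirichlet form $\DF$ \cite{Kig}. A hierarchical field with $F_0=0$ is given by a $1$-form $A$ on $\SG_\infty$ that is exact on each copy. After a gauge transformation on each copy \cite{HR,HKMRS}, the magnetic form $\DF^A$ is the sum of the forms $\DF$ of the copies, and the field appears only in the gluing phases $\omega_n$. We close $\DF^A$ from the compactly supported functions, with no condition at $o$, and write $\Mag^A$ for the associated magnetic Laplacian.

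\begin{thm}\label{thm:ac}
\begin{enumerate}[(a)]
\item If $F_n=\pi/2$ for all $n$, then $H$ has absolutely continuous spectrum on $\Gamma_+$. The set of energies at which the spectral measure of $\delta_o$ has positive density has Lebesgue density one at $0$ from the left.
\item If $F_0=0$, $F_1=-\pi/2$ and $F_n=\pi/2$ for $n\geq2$, then $\Mag^A$ has absolutely continuous spectrum on $\SG_\infty$.
\end{enumerate}
\end{thm}

In (a) the flux is $\pi/2$ through each $0$-cell and $\pi$ through each hole. In both cases $\Omega_n=i$ for all $n$.

On the lattice let $M_n=\Lambda_n+z/2$. On the fractal let $M_n(z)$ take the corner values of a solution of $-\Mag^A\psi=z\psi$ on an $n$-cell to minus its normal derivatives. Solutions on the fractal glue when they are continuous and their normal derivatives sum to zero \cite[Section~3]{HKMRS}, so the proof of Lemma~\ref{lem:dec} applies to both models. Thus $M_n=d_n+a_nR+b_nR^{-1}$ has eigenvalues $m_{n,k}=d_n+a_n\zeta^{-k}+b_n\zeta^k$, and
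\begin{equation}\label{eq:decM}
m_{n+1,k}=d_n-N_{n,k}/D_{n,k},\qquad D_{n,k}=2d_n+a_n\omega+b_n\omega^{-1},
\end{equation}
with $N_{n,k}$ as in Lemma~\ref{lem:dec}. Let $\mathcal Q_z$ be the form $\DF^A(\psi)-z\|\psi\|^2$ on the fractal. On the lattice let it be $\langle\psi,(H-z)\psi\rangle$, with the $z$ term given weight $1/2$ at corners. If $\psi$ is the solution on an $n$-cell with corner values $f$, then $\langle f,M_nf\rangle=-\mathcal Q_z(\psi)$. This has the following consequences. We write $\C_+$ for the upper half plane and $\Prob_z$ for harmonic measure on $\R$ at $z\in\C_+$.

\begin{enumerate}[({H}1)]
\item Each $m_{n,k}$ is meromorphic, is real on $\R$, and maps $\C_+$ to itself. So it has positive derivative on $\R$ away from its poles, and it carries $\Prob_z$ to $\Prob_{m_{n,k}(z)}$. The same holds for $D_{n,k}/2$, which is a convex combination of the $m_{n,l}$.
\item The map $(m_{n,k})_k\mapsto(m_{n+1,k})_k$ is a holomorphic self-map of $\C_+^3$, because it is a Schur complement. It fixes $(i,i,i)$. By the Schwarz--Pick lemma, the largest hyperbolic distance from $i$ to an $m_{n,k}(z)$ is non-increasing in $n$.
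\item As $n\to\infty$ all three $m_{n,k}$ converge on $\C_+$ to one function $m$. The Green function at $(o,o)$ is $-1/(m+z/2)$ on $\Gamma_+$ and $-1/m$ on $\SG_\infty$.
\end{enumerate}

To check (H3), take real $z<-4$, so that $\mathcal Q_z$ is positive. Let $-m(z)$ be the infimum of $\mathcal Q_z$ over compactly supported $\psi$ on the one-sided space with $\psi(o)=1$. The formulas for the Green function follow from this definition. Extension by zero gives $-d_n\geq-m$. Placing copies of a near minimizer at the three corners of a large cell gives $\limsup_n(-m_{n,k})\leq-m$ for each $k$. Since $d_n$ is the mean of the $m_{n,k}$, all three converge to $m$. Vitali's theorem extends the convergence to $\C_+$.

By (H3), it is enough to show that $\im m(E+i0)>0$ on a suitable set of positive measure. We do so by following \eqref{eq:decM} at real energies, ignoring the countably many at which some $M_n$ has a pole. We drop the index $n$ and use a prime for level $n+1$. At a real energy $b=\bar a$. If the $m_k$ are distinct, define
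\[
s=\frac ab,\qquad u=s^3,\qquad w=d-\frac{b^2}{a}=x+iy,\qquad \rho=\frac xy .
\]
Then $y\neq0$, and direct substitution gives
\begin{equation}\label{eq:coords}
\frac{m_k-\bar w}{m_k-w}=s\zeta^k,\qquad |a|\,|1-u|=2|y| .
\end{equation}
The first identity determines $w$ and $s$ from the $m_k$. It says that the scattering matrix of the cell relative to the impedance $w$ is a multiple of a cyclic shift. So the cell acts as a circulator, sending a wave that enters at one corner out through the next. When $\rho=0$ adjacent cells are matched, and waves run along the edges of the gasket without loss. We will show that $\rho_n\to0$ on a set of positive measure.

\begin{lem}\label{lem:circ}
Let $p=1+i\rho$ and $\kappa=-\Omega p-u\bar p^2$. Then
\begin{equation}\label{eq:Dsmall}
\min_k|D_k|\leq3|a|\bigl(|p||\kappa|+\rho^2\bigr).
\end{equation}
If $|\kappa|>\rho^2$, then the $m_k'$ are distinct and
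\begin{equation}\label{eq:circ}
w'=w+\frac{2iy\rho^2}{\kappa-\rho^2},\qquad u'=-\frac1{u\Omega^2}\Bigl(\frac{\kappa-\rho^2}{\bar\kappa-\rho^2}\Bigr)^3 .
\end{equation}
\end{lem}
\begin{proof}
Let $V=\omega+\bar ps$, where $\omega=\omega_n\zeta^k$. Using $d-\bar w=a^2/b$ and $w=iy\bar p$ in \eqref{eq:decM}, we get $(m_k'-\bar w)D_k=2iyaV$. Combining this with its complex conjugate gives
\[
D_k=aV+b\bar V,\qquad \frac{m_k'-\bar w}{m_k'-w}=-s\frac{V}{\bar V}.
\]
The three values of $V$ are at mutual distance $\sqrt3$, so two of them have modulus at least $\sqrt3/2$. Their product is $\Omega+u\bar p^3=-\bar p\kappa-\rho^2\Omega$. This proves \eqref{eq:Dsmall}.

Next, $V\cdot(p\omega^2-s\omega+\bar ps^2)=\rho^2s\omega^2-\kappa$, and the second factor on the left is a real multiple of $s\omega$. Therefore
\[
\frac{m_k'-\bar w}{m_k'-w}=\frac{T_k+\bar\gamma}{1+\gamma T_k},\qquad\text{where}\quad \gamma=\frac{\rho^2}{\kappa},\quad T_k=-\frac{\kappa}{\bar\kappa s\omega^2}=T_0\zeta^k .
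\]
So $m_k'$ is the image of $T_k$ under a M\"obius map that takes the unit circle to the real line. Comparing with \eqref{eq:coords}, $w'$ is the image of $T=\infty$, which gives $(w'-w)/(w'-\bar w)=\gamma$. The point sent to $\infty$ is $T=(1-\bar\gamma)/(1-\gamma)$, which gives $s'=T_0(1-\gamma)/(1-\bar\gamma)$. These are the formulas \eqref{eq:circ}.
\end{proof}

Now let $\Omega=i$, and suppose that $|\rho|\leq1$ and $|\kappa|>4\rho^2$. Write $\gamma=\rho^2/\kappa$ and $\xi=|\rho/\kappa|$. Squaring the identity $|\kappa+ip|=|p|^2$ gives
\begin{equation}\label{eq:key}
2\im\frac1\kappa=1-2\rho\re\frac1\kappa-\frac{\rho^2|p|^2}{|\kappa|^2}=1+O(\xi+\xi^2).
\end{equation}
We also have $p\kappa=iu\bar\kappa-u\bar p\rho^2$. By \eqref{eq:circ}, $\rho'=(\rho-2\im g)/(1+2\re g)$ and $y'=y(1+2\re g)$, where $g=\gamma/(1-\gamma)$. Hence
\begin{equation}\label{eq:est}
\begin{gathered}
\rho'=\rho-\rho^2\bigl(1+O(\xi+\xi^2)\bigr),\\
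y'=y\bigl(1+O(|\gamma|)\bigr),\qquad u'=-iu^2p^{-3}\bigl(1+O(|\gamma|)\bigr).
\end{gathered}
\end{equation}
This is where the choice of flux matters. At $\rho=0$ and for $\Omega\neq\pm i$, the function $\im(1/\kappa)$ has a pole at $u=-\Omega$. For $\Omega=i$ it is constant, so a small positive $\rho$ decreases steadily.

\begin{prop}\label{prop:ac}
Suppose $\Omega_n=i$ for all $n$. Suppose that at some level $n_0$ we have $u\to i$, $\rho\to0$ and $y\to y_*\in\R\setminus\{0\}$ as $E\to E_0$, and that $\rho>0$ near $E_0$ on one side. Then $\{E:\im m(E+i0)>0\}$ has density one at $E_0$ from that side.
\end{prop}
\begin{proof}
\emph{Step 1: the first levels.} By \eqref{eq:coords} the $m_{n_0,k}$ are finite and distinct at $E_0$, so $w$ and $u$ are analytic there. Let $\eta=\arg(u/i)-3\rho$. We differentiate $\arg u=-2\sum_k\arg(m_k-w)$ in $E$, using $\sum_k(m_k-w)^{-1}=3i/(2y)$ and $x(E_0)=0$. At level $n_0$ this gives
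\[
\dot\eta(E_0)=-2y_*\sum_k\frac{\dot m_k}{|m_k-w|^2},
\]
which is non-zero by (H1). While $|\eta|\leq1.1$ and $\rho$ is small we have $|\kappa|\geq1$. Then \eqref{eq:est} gives $\eta'=2\eta+O(\rho^2)$, $\rho'=\rho(1+O(\rho))$ and $y'=y(1+O(\rho^2))$.

Write $E=E_0\pm2^{-n}t$, with the sign of the given side. There is a constant $\beta\neq0$ such that $\eta_{n_0}=2^{n_0-n}\beta t+O(4^{-n})$. Let $I_n$ be the interval of energies with $0<t\leq1/|\beta|$. For large $n$, induction on $j$ shows that for $n_0\leq j\leq n$ and uniformly on $I_n$,
\[
0<\rho_j=O(2^{-n}),\qquad y_j=y_*+O(2^{-n}),\qquad \eta_j=2^{j-n}\beta t+O(2^j4^{-n}).
\]
In particular $w_n\to iy_*$ and $u_n\to ie^{i\beta t}$, uniformly in $t$.

\emph{Step 2: a bound on resonances.} Let $z_n=E_0+i2^{-n}$ and $\Prob=\Prob_{z_n}$. On $I_n$ this measure is comparable to normalized Lebesgue measure. Constants below do not depend on $n$ or $j$.

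The points $m_{n,k}(z_n)$ stay in a compact subset of $\C_+$. Otherwise, by (H1), some $m_{n,k}$ would converge in probability to a constant in $\R\cup\{\infty\}$ along a subsequence. By \eqref{eq:coords} so would $u_n$ on $I_n$, contrary to Step~1. By (H2), all $m_{j,k}(z_n)$ with $j\geq n$ then lie in a fixed hyperbolic disc. The disc is convex, so (H1) gives
\begin{equation}\label{eq:boole}
\Prob\bigl(|D_{j,k}|\leq t\bigr)\leq Ct\qquad\text{for all $j\geq n$ and $t>0$.}
\end{equation}

For $j\geq n$, let $\mathcal G_j$ be the set of $E\in I_n$ at which the $m_{j,k}$ are distinct, $0<\rho_j\leq2/j$ and $\frac12\leq y_j/y_*\leq2$. By Step~1, $\mathcal G_n=I_n$ for large $n$. Suppose $E\in\mathcal G_j$ and $|\kappa_j|\leq t$, where $j^{-5/4}\leq t\leq\frac14$. Then $u_j$ is close to $-i$, so $|a_j|\leq C$ by \eqref{eq:coords}, and \eqref{eq:Dsmall} gives $\min_k|D_{j,k}|\leq Ct$. By \eqref{eq:boole},
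\[
\Prob\bigl(\mathcal G_j\cap\{|\kappa_j|\leq t\}\bigr)\leq Ct\qquad\text{for all }t\geq j^{-5/4}.
\]
Let $\varepsilon_j=\min\{1,j^{-5/2}|\kappa_j|^{-2}\}$ on $\mathcal G_j$, and $\varepsilon_j=0$ elsewhere. Integrating the last bound gives $\int\varepsilon_j\,d\Prob\leq Cj^{-5/4}$. By Markov's inequality, the set
\[
\mathcal B_n=\Bigl\{E\in I_n:\sum_{j\geq n}\varepsilon_j\leq n^{-1/8}\Bigr\}
\]
satisfies $|I_n\setminus\mathcal B_n|\leq Cn^{-1/8}|I_n|$.

\emph{Step 3: $\mathcal B_n\subset\mathcal G_j$ for all $j\geq n$, if $n$ is large.} Suppose $E\in\mathcal B_n$ lies in $\mathcal G_n,\dotsc,\mathcal G_j$. For $n\leq l\leq j$ we have $\varepsilon_l<1$, and so
\[
\xi_l^2\leq4l^{1/2}\varepsilon_l,\qquad |\gamma_l|=\rho_l\xi_l\leq2(\varepsilon_l+l^{-3/2}).
\]
Thus \eqref{eq:est} applies. It gives $\rho_{l+1}=\rho_l(1-\rho_l\theta_l)$ with $|\theta_l-1|\leq\frac14+Cl^{1/2}\varepsilon_l$. In particular $|\rho_l\theta_l|<1$, so $\rho_{l+1}>0$ and $1/\rho_{l+1}\geq1/\rho_l+\theta_l$. Summing, and using $1/\rho_n\geq n$, we get
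\[
\frac1{\rho_{j+1}}\geq\frac34(j+1)-Cj^{1/2}\geq\frac{j+1}2 .
\]
Also $|\log(y_{j+1}/y_n)|\leq C\sum_l|\gamma_l|\leq Cn^{-1/8}$. So $E\in\mathcal G_{j+1}$.

\emph{Step 4: boundary values.} By \eqref{eq:coords} and Step~3, $|a_j|\geq|y_*|/2$ on $\mathcal B_n$ for all $j\geq n$. We finish with a value distribution argument, as in \cite{BP}. The boundary value $m(E+i0)$ is finite almost everywhere. Suppose it is real on a set $\mathcal B\subset\mathcal B_n$ of positive measure. Let $f_j=(m_{j,k}-i)/(m_{j,k}+i)$ and $f=(m-i)/(m+i)$. These functions are bounded and holomorphic, and $f_j\to f$ on $\C_+$ by (H3). So their boundary values converge weak-$*$. Since $|f_j|=|f|=1$ on $\mathcal B$,
\[
\int_{\mathcal B}|f_j-f|^2\,d\Prob=2\int_{\mathcal B}\bigl(1-\re(f_j\bar f)\bigr)\,d\Prob\to0 .
\]
Hence all three $m_{j,k}$ converge in measure to $m$ on $\mathcal B$. Then $a_j\to0$ in measure on $\mathcal B$, which is a contradiction. So $\im m(E+i0)>0$ almost everywhere on $\mathcal B_n$. Since $|\mathcal B_n|/|I_n|\to1$ and $|I_{n+1}|=|I_n|/2$, the proposition follows.
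\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
(a) Here $d_0=E/2$ and $a_0=-e^{i\pi/6}$, so $w_0=E/2-i$, $u_0=-1$ and $\rho_0=-E/2$. As $E\to0$ we have $\kappa_0\to1-i$, and \eqref{eq:est} gives $\rho_1=-E/2+O(E^2)$, $y_1\to-1$ and $u_1\to-i$. Now $\kappa_1\to0$, so the next step needs care. The functions $a_1$ and $D_{1,k}$ are analytic at $0$, and $|D_{1,k}|\geq c|E|$ near $0$ by (H1). By \eqref{eq:Dsmall}, $|\kappa_1|\geq c'|E|$. So $\xi_1=O(1)$ and $\gamma_1=O(E)$, and \eqref{eq:est} gives $\rho_2=-E/2+O(E^2)$, $y_2\to-1$ and $u_2\to i$. Proposition~\ref{prop:ac} applies with $n_0=2$, on the left of $E_0=0$.

(b) The $0$-cells carry no field, so $a_0=b_0$ by reflection symmetry. With $\delta=2d_0/a_0$, \eqref{eq:decM} becomes
\[
m_{1,k}=a_0(\delta-2)\Bigl(\frac12+\frac1{\delta+v_k}\Bigr),\qquad v_k=\omega_0\zeta^k+\bar\omega_0\zeta^{-k}.
\]
The triple $(v_k)$ has $w=-i$ and $u=-1$. Transforming \eqref{eq:coords} by this M\"obius map gives
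\[
y_1=a_0\frac{\delta-2}{\delta^2+1},\qquad \rho_1=\frac{(\delta+1)^2}2,\qquad u_1=-\Bigl(\frac{\delta-i}{\delta+i}\Bigr)^3 .
\]
At $z=0$ we have $m_{0,0}=0>m_{0,1}$. As $z$ increases to the lowest Dirichlet eigenvalue of SG, both functions increase. Moreover $m_{0,0}\to+\infty$, because the ground state is symmetric and positive and so has non-zero normal derivatives. Hence $m_{0,0}+m_{0,1}=a_0(\delta+1)$ has a simple zero $E_0$ in this range, at which $a_0=(m_{0,0}-m_{0,1})/3>0$. At $E_0$ we have $\delta=-1$, so $u_1=i$, $\rho_1=0$ and $y_1\neq0$. Also $\rho_1>0$ nearby on both sides. Proposition~\ref{prop:ac} applies with $n_0=1$.
\end{proof}

\begin{cor}
Let $F_n=\pi/2$ for all $n$. Then $H$ has absolutely continuous spectrum on the $4$-regular graph formed by joining two copies of $\Gamma_+$ at $o$. On every Sierpinski lattice the spectrum of $H$ has positive Lebesgue measure.
\end{cor}
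\begin{proof}
On the joined graph the Green function at $(o,o)$ is $-1/(2m)$, which gives the first claim. A point of the essential spectrum on $\Gamma_+$ has a Weyl sequence of finitely supported functions that vanish at $o$. Each of them is supported in the interior of some cell, so it can be copied to any Sierpinski lattice. This gives the second claim.
\end{proof}

\end{document}
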